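\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{The boundary of chaos for dissipative diffeomorphisms of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every mildly dissipative $C^r$ diffeomorphism of the disc, $2\le r\le\infty$, can be approximated in the $C^r$ topology by Morse--Smale diffeomorphisms or by diffeomorphisms with a horseshoe. This is the weak Palis conjecture for that class. The main point is that complete period doubling cascades are not robust. We show that, for a dense set of mappings, a robust cascade would have an exact model on the interval, and we lift a horseshoe from that model to the disc.
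\end{abstract}
\maketitle

\section{Introduction}

Two conjectures describe the passage from simple to chaotic dynamics.

\medskip\noindent\textbf{Boundary of Chaos Conjecture.}
\emph{A mapping with zero topological entropy and periodic orbits of arbitrarily large period is a $C^r$ limit of mappings with positive entropy, and also of mappings with finitely many periods.}

\medskip\noindent\textbf{Weak Palis Conjecture.}
\emph{Every $C^r$ diffeomorphism is a $C^r$ limit of Morse--Smale diffeomorphisms or of diffeomorphisms with a transverse homoclinic orbit.}

\medskip
Clark and Trejo \cite{CT} proved the first conjecture for interval mappings with critical points of even order, when $r\geq3$. The cascades seen in experiments occur in dissipative flows, whose return maps are invertible and contract area. For such mappings of the disc, Crovisier, Pujals and Tresser \cite{CPT} posed its two halves as questions. The second conjecture, see \cite{Pa}, is a theorem for $r=1$ \cite{PS,BGW,Cr}. The local perturbations used there are not small in the $C^2$ topology. On the interval they have been replaced by complex methods \cite{KSS}, which have no known counterpart on surfaces.

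\subsection{Main results}
Let $\D$ be the closed disc. A \emph{dissipative diffeomorphism} is an embedding $f\colon\D\to\operatorname{int}\D$ with $|\det Df|<1$. It is \emph{mildly dissipative} if, for every ergodic measure not supported on a hyperbolic sink, the component $W^s_\D(x)$ of the stable manifold through almost every $x$ separates $\D$. This class was introduced in \cite{CP1}. It contains $C^2$-open sets, the extensions with small Jacobian of arbitrary $C^2$ interval mappings, and H\'enon mappings with $0<|b|<1/4$, restricted to a trapped disc.

\begin{thmx}\label{A}
Let $r\in\{2,3,\dots,\infty\}$. Every mildly dissipative $C^r$ diffeomorphism of the disc is a $C^r$ limit of Morse--Smale diffeomorphisms or of diffeomorphisms with a transverse homoclinic orbit.
\end{thmx}

In particular, the infinitely renormalizable mappings with zero entropy are nowhere dense in this class, and each of them lies on at least one of the two boundaries in the first conjecture. We do not prove that each of them lies on both. Theorem~\ref{A} follows from the next two results. Cascades are defined in Section~\ref{s:prelim}. Roughly speaking, a cascade is \emph{non-degenerate} if tangencies between its centre and stable directions are quadratic and recur slowly, see Definition~\ref{d:nondeg}.

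\begin{thmx}\label{B}
A mildly dissipative $C^\infty$ diffeomorphism with zero entropy and a non-degenerate cascade is a $C^\infty$ limit of diffeomorphisms with positive entropy.
\end{thmx}

\begin{thmx}\label{C}
In any $C^\infty$-open set of mildly dissipative diffeomorphisms with zero entropy, those whose cascades are all non-degenerate are dense.
\end{thmx}

For $r\geq2$, instability of cascades was known near the Feigenbaum fixed point \cite{CEK,GST,dCLM}. More recently, Crovisier, Lyubich, Pujals and Yang \cite{CLPY1,CLPY3} and Yang \cite{Ya} developed a non-perturbative renormalization theory for mappings with a single, regular, critical orbit. We owe to them the idea of using Pesin theory to see that deep renormalizations are almost one-dimensional. In our setting there might a priori be infinitely many critical orbits, the renormalization domains might not shrink to points, and no a priori bounds are available.

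\subsection{Outline of the paper}
Section~\ref{s:prelim} recalls the structure theory of \cite{CPT}. In Section~\ref{s:entropy} we prove that renormalization domains are never exponentially close to one another, and we reduce Theorem~\ref{A} to Theorems~\ref{B} and~\ref{C}. Section~\ref{s:generic} proves Theorem~\ref{C} by random perturbation, in the spirit of \cite{KH} and of the parameter exclusion in \cite{BC}.

The rest of the paper proves Theorem~\ref{B}. In Section~\ref{s:folds} we show that if two domains come very close at a fold, and were not close in the past, then a small perturbation creates a horseshoe. This leaves only finitely many critical fibres. In Section~\ref{s:chaos} we construct a $C^\infty$ interval mapping whose renormalizations are superexponentially close to those of the diffeomorphism. As in \cite{CT}, positive entropy is then found in a model and transferred back. For the model we use Smania's hyperbolicity theorem \cite{Sm3}.

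\subsection{Standing assumptions}
Unless otherwise stated, $f$ is mildly dissipative, of class at least $C^2$, and has zero entropy. The letters $c$ and $C$ denote positive constants.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and terminology}
A \emph{trapped cycle} of period $p$ is a union of disjoint closed discs $U_j$, $j\in\mathbb Z/p$, with $f(U_j)\subset\operatorname{int}U_{j+1}$. A \emph{cascade} is a nested sequence of trapped cycles with periods $p_n=2^np_0$. Let $X_n$ be the maximal invariant set of the $n$-th cycle. Its components are $p_n$ continua, permuted cyclically, which we call the \emph{pieces of level $n$}. The forward images of the $n$-th cycle are trapped cycles which shrink to $X_n$. The components of $\Lambda=\bigcap X_n$ are the \emph{fibres}, or pieces of level $\infty$. No fibre is periodic.

\subsection{Background in dynamics}
A $C^2$ surface diffeomorphism with a non-atomic hyperbolic measure, in particular one with positive entropy, has a transverse homoclinic orbit \cite{Ka}. Hence zero entropy is a closed condition. If the length of a smooth arc grows exponentially under a $C^\infty$ mapping, then the entropy is positive \cite{Yo}.

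A periodic point is \emph{stabilized} if it is fixed with an eigenvalue $\le-1$, or if it is not fixed and has an unstable branch accumulating on a fixed point.

\begin{thm}[\cite{CPT}]\label{t:CPT}
Under the standing assumptions:
\begin{enumerate}
\item Each chain-recurrence class is either \emph{periodic}, that is, the orbit of a continuum on which an iterate of $f$ is the identity, or the set $\Lambda$ of a cascade. In the second case almost every fibre is a point and $f|_\Lambda$ is uniquely ergodic. The union of the classes of the second kind is compact, and the periods are bounded outside any neighbourhood of it.
\item The curves $W^s_\D(z)$ of a stabilized orbit of period $k$ cut off $\max(k,2)$ pairwise disjoint \emph{decorated regions}. A periodic orbit which is neither fixed nor stabilized visits cyclically the decorated regions of some stabilized orbit.
\end{enumerate}
\end{thm}

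We consider only the cascades that occur in (1). By \cite{Ka}, the Lyapunov exponents of the measure on $\Lambda$ are $0$ and $\log b$, for some $b\in(0,1)$.

\begin{lem}\label{l:leaf}
Let $R,R'$ be the two pieces of level $n+1$ in a piece of level $n$, and let $U\supset R\cup R'$ be a disc trapped by $F=f^{p_n}$. Then $R$ and $R'$ are separated in $U$ by $W^s_U(z)$, for a periodic point $z\in X_n\setminus X_{n+1}$ of period at most $2p_n$ which is not a sink.
\end{lem}
\begin{proof}
The mapping $F|_U$ satisfies the standing assumptions. By Brouwer's theorem $R$ contains a periodic point. No point of $R\cup R'$ is fixed or stabilized for $F$, since this set is an attractor without fixed points. So Theorem~\ref{t:CPT}(2) gives a stabilized orbit whose stable curves avoid $R\cup R'$, with $R$ and $R'$ in different decorated regions. There are only two regions, because $F^2(R)=R$. A separating curve meets the piece of level $n$, so the orbit lies in that piece.
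\end{proof}

\subsection{Stable curves}
Fix $\beta\in(0,1)$ and then $\chi>0$ much smaller than $|\log\beta|$. A point $x$ is \emph{$C$-good up to time} $q\le\infty$ if, for $0\le i\le i+j\le q$,
\[
|\det Df^j(f^ix)|\le C\beta^j,\qquad \|Df^j(f^ix)\|\le Ce^{\chi j},\qquad \|Df^j(x)\|\geq C^{-1}e^{-\chi j}.
\]
The most contracted directions of $Df^j(x)$ then converge exponentially, and Pesin's construction gives the following finite time stable manifold theorem. See \cite[Theorem 5]{CP1} and \cite{CLPY2}.

\begin{lem}\label{l:pesin}
There is $C_0$, uniform on $C^2$-compact sets of mappings, with the following property. If $C\geq2$ and $x$ is $C$-good up to time $q$, then $x$ lies on a curve $S$, of length $C^{-C_0}$ on each side, whose direction varies by less than $1/100$, and such that for $z\in S$ and $j\le q$,
\[
\|Df^j|_{T_zS}\|\le C^{C_0}\beta^{j/2},\qquad \|Df^j(z)\|\geq C^{-C_0}\|Df^j(x)\|.
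\]
\end{lem}

We call $S$ the \emph{stable curve} of $x$. Good points are supplied by Pliss' lemma, in the following form.

\smallskip
\noindent\textbf{(P)} Suppose that $|\det Df^j|\le C_\eta\beta^j$ and $\|Df^j\|\le C_\eta e^{\eta j}$ on a forward invariant set, where $\eta\ll\chi$. If $x$ lies in this set, $q$ is large and $\|Df^q(x)\|\geq e^{-\eta q}$, then all but a proportion $O(\eta/\chi)$ of the points $f^ix$, $i<q$, are $C$-good up to time $q-i$. Here $C$ does not depend on $x$ or $q$. The same holds, with $q=\infty$, for an ergodic measure with a non-negative exponent.

\section{Entropy and renormalization}\label{s:entropy}

\begin{lem}\label{l:unif}
For each $\eta>0$ there is $C_\eta$ with the following property. For each $\delta>0$ there is a finite union $\NN$ of trapped cycles such that, for all $g$ sufficiently $C^1$-close to $f$:
\begin{enumerate}
\item $\|Dg^j\|\le C_\eta e^{\eta j}$ on $\NN$ for all $j\geq0$;
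\item in each cycle, all but a proportion $\delta$ of the discs have diameter less than $\delta$;
\item the recurrent points of $g$ outside $\NN$ are periodic, with bounded period, and the pieces of $g$ of large period lie in $\NN$.
\end{enumerate}
Moreover, every $g$ that is $C^2$-close to $f$ is mildly dissipative.
\end{lem}
\begin{proof}
Each aperiodic class is uniquely ergodic with top exponent zero, so $\|Df^{j_0}\|<e^{\eta j_0}$ near it for some $j_0$. By compactness (1) holds on a trapped neighbourhood of the union of these classes. Since almost every fibre is a point, finitely many smaller cycles satisfy (2) and still cover the union.

As $g\to f$, recurrent orbits outside $\NN$ accumulate, along a subsequence, on a single periodic class of $f$. By dissipation, this class is a sink or lies on normally attracting arcs. The centre manifold theorem shows that the orbits are periodic, with bounded period. A point in a piece of large period has a recurrent point of $\operatorname{int}\NN$ in its $\alpha$-limit set, so it lies in $\NN$. This proves (3).

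For the last statement we argue as in \cite[Theorem 1]{CP1}. Let $g_i\to f$, and let $\mu_i$ be ergodic measures which are not sinks and whose supports accumulate on one class of $f$. If the class is periodic, the $\mu_i$ are periodic orbits of bounded period, and their stable manifolds converge to one for $f$. Otherwise $\mu_i$ tends to the measure $\mu$ of the class. By (P), the $C$-good points have $\mu_i$-measure at least $1/2$, for a fixed $C$. So they accumulate on a set of $\mu$-measure at least $1/2$, and stable manifolds of $C$-good points vary continuously. In both cases the stable manifolds of $\mu_i$ separate $\D$ for large $i$.
\end{proof}

Call a $C$-good point \emph{fenced} if its stable curve is at least $100$ times longer than the diameter of the disc of $\NN$ containing it. Choosing first $\eta$ and then $\delta$, we can make the proportion of fenced points in (P) as close to one as we like. This use of small discs comes from \cite{CPT}.

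\begin{prop}\label{p:sep}
Let $\mathcal K$ be a $C^2$-compact set of mappings satisfying the standing assumptions. There is a function $\psi(t)=o(t)$ such that, for every cascade of every $f\in\mathcal K$ and all large $n$,
\[
\dist(x,Q')\geq e^{-\psi(p_n)}
\]
whenever $x\in X_{n+3}$ and $Q'\not\ni x$ is a piece of level $n$. Moreover, $\|Df^j\|\le e^{\psi(p_n)}$ on $X_n$ for $0\le j\le p_n$.
\end{prop}
\begin{proof}
Countably many functions which are $o(t)$ are eventually dominated by a single one, so we may fix $p_0$. The second estimate follows from Lemma~\ref{l:unif}. If the first fails, then along a convergent sequence of mappings we have $p=p_n\to\infty$ and $\dist(x,Q')\le e^{-cp}$. Near the pieces, the first and second derivatives of $f^j$, $j=O(p)$, are $e^{o(p)}$.

\step{Step 1: no piece of level $n+3$ has exponentially small diameter.}
On the convex hull of such a piece, the derivative of the return map would be exponentially close to a matrix $B$, with $\|B\|\le e^{o(p)}$ and $\det B$ exponentially small. If $|\operatorname{tr}B|\le1/2$, the return map contracts an adapted norm. If not, its inverse preserves and expands a cone about the stable direction of $B$. No chord of the invariant piece lies in this cone, so the return map preserves or reverses the order along the other eigendirection. In both cases all recurrent points of the piece are periodic, which is false.

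\step{Step 2.} Let $Q\ni x$ be the piece of level $n$. After at most $p$ iterations we may assume that each of the eight pieces of level $n+3$ in $Q$ contains a point which is fenced for all time. The eight stable curves cross the disc containing $Q$ and $Q'$. Each avoids $Q'$ and the other seven pieces. They are linearly ordered, and four of them lie on one side of $Q'$, say $S_1<S_2<S_3<S_4<Q'$.

The piece that meets $S_1$ lies to the left of $S_2$. It contains a point $f^{kp}x$, $k<8$, which is within $e^{-cp/2}$ of $Q'$. So $S_2$ and $S_4$ come this close to each other. Choose $q$ with $\beta^{q/2}\approx e^{-cp}$. Then $f^q(S_2\cup S_4)$ has diameter at most $e^{-cp/3}$. On the other hand, by Lemma~\ref{l:pesin}, a transverse segment of length $e^{-cp/8}$ starting on $S_2$ has its endpoints mapped at least $e^{-cp/4}$ apart. Hence the two curves stay within $e^{-cp/8}$ of each other across the disc. The piece that meets $S_3$ lies between them, so its image under $f^p$ is exponentially small. This contradicts Step 1.
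\end{proof}

\begin{proof}[Proof that Theorems~\ref{B} and~\ref{C} imply Theorem~\ref{A}]
Suppose that $f$ is not a limit of mappings with a transverse homoclinic orbit. By \cite{Ka} and Lemma~\ref{l:unif}, all nearby mappings satisfy the standing assumptions. By Theorems~\ref{B} and~\ref{C}, a dense set of them has no cascade. Lemma~\ref{l:unif}(3), with $\NN=\emptyset$, shows that this is an open condition. A Kupka--Smale mapping satisfying it has a finite chain-recurrent set by Theorem~\ref{t:CPT}, so it is Morse--Smale.
\end{proof}

\section{Non-degenerate cascades}\label{s:generic}

\subsection{Scales}
From now on $f$ is $C^\infty$. Fix a cascade and take $\beta=b^{0.9}$.

To avoid a long hierarchy of constants we argue with sequences. All objects depend on an index, which we suppress. Limits are taken along a fixed non-principal ultrafilter, and assertions hold for a set of indices in it. A \emph{scale} is a sequence $m\to\infty$. Put
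\[
\e=b^m,\qquad \nu(a)=\lim\frac{\log|a|}{\log\e},\qquad f^{[t]}=f^{\lfloor tm\rfloor},\qquad x(t)=f^{[t]}(x),
\]
where $t\in\mathbb R$ does not depend on the index. We use the last notation for sets too. A quantity is \emph{small} if $\nu>0$, \emph{appreciable} if it is not small, and \emph{tame} if $\nu\geq0$. We write $a\lesssim a'$ for $\nu(a)\geq\nu(a')$. From now on, \emph{near} means at a small distance. A function is tame if each of its derivatives is, and a chart is tame if it and its inverse are. By a diagonal argument, what holds on every small neighbourhood of a set holds on some neighbourhood of appreciable radius.

A piece of level $N\le\infty$ is \emph{admissible} if $p_N/m\to\infty$, and its points are then called admissible too. For $t\geq0$, the mapping $f^{[t]}$ is tame near admissible points, by Lemma~\ref{l:unif}, and $\nu(\det Df^{[t]})=t$ there, by unique ergodicity. Proposition~\ref{p:sep} gives:

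\smallskip
\noindent\textbf{(S)} An admissible point $x$ is not near any piece of period $O(m)$ which does not contain it. In particular, $f^jx$ is not near $x$ for $0<j=O(m)$.

\smallskip
For an admissible point $x$ and $s<t$, let
\[
\lambda(s,t)=\nu\big(\|Df^{[t-s]}(x(s))\|\big)\geq0.
\]
Pull back the conformal structure at $x(t)$ to $x$. This is a path in the hyperbolic plane. After rescaling, it converges to a $1$-Lipschitz path $\omega$ in a real tree, with
\[
d(\omega(s),\omega(t))=t-s-2\lambda(s,t).
\]
We say that $x$ is \emph{regular} on $[s,t]$ if $\lambda(s,t)=0$, that is, if $\omega$ is a unit speed geodesic there. This passes to subintervals, and to orbits which are near that of $x$ at time $s$.

Let $x$ be regular on $[-T,0]$. Take a segment through $x(-T)$ in a direction which $Df^{[T]}$ maps to an appreciable vector. Its image is a tame curve through $x$, called a \emph{strand of order $T$}. Let $(u,w)$ be a tame chart at $x$ in which the strand is $\{w=0\}$. Then $(u,\e^{-T}w)\circ f^{[T]}$ is a tame chart at $x(-T)$. Indeed, its first component is a tame submersion, its second vanishes on the segment, and its Jacobian is tame and appreciable. In these charts
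\begin{equation}\label{e:nf}
f^{[T]}(u,w)=(u,\e^Tw).
\end{equation}
We call $u\circ f^{[T]}$ a \emph{leaf coordinate of order $T$} at $x(-T)$. By \eqref{e:nf}, strands of order at least $T$ agree up to $\lesssim\e^T$, even for two different orbits which are near at time $-T$. Likewise, leaf coordinates of order at least $T$ agree up to $\lesssim\e^T$ after a tame change of variable.

\begin{defn}\label{d:nondeg}
The cascade is \emph{non-degenerate} if the following hold for every scale and every admissible point $x$.
\begin{enumerate}
\item Either $x$ is regular on all intervals, or there is a unique time $t$ such that $x$ is regular on the intervals in $(-\infty,t]$ and in $[t,\infty)$. In that case we say that $x$ \emph{turns} at time $t$.
\item If $x$ turns at time $0$, then the restriction of a leaf coordinate to a strand has an appreciable second derivative at $x$.
\end{enumerate}
\end{defn}

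In the situation of (2), take a strand and a leaf coordinate $\xi$ of high order $T$. The Morse lemma gives a tame \emph{fold chart} $(u,w)$ in which the strand is $\{w=0\}$ and, up to a sign and an additive constant,
\[
\xi=u^2+w.
\]
By \eqref{e:nf}, $\lambda(-T,T)=\min\{T,\nu(u(x))\}$. Its limit as $T\to\infty$ is the \emph{depth} of the turn, and is positive.

\subsection{Boxes}

\begin{lem}\label{l:box}
There is a trapped cycle $\NN\supset\Lambda$ with the following property. Let $x$ be admissible and regular on $[-2T,0]$. Let $(u,w)$ be a tame chart in which a strand of order at least $2T$ is $\{w=0\}$, and let $\rho\geq|u(x)|$ be small. Then there are $q\le2Tm$ and a box
\[
\{|u|\le\rho,\ w_-(u)\le w\le w_+(u)\},\qquad \e^{3T}\le\pm w_\pm\le\e^T,
\]
whose top and bottom sides are disjoint from $f^q(\NN)$.
\end{lem}

So an admissible piece can leave the box only through a vertical side.

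\begin{proof}
By (P) there is $q\in[1.9Tm,2Tm]$ such that $f^{-q}x$ is fenced up to time $q$. Through the points of its stable curve draw parallel transverse segments of length $\rho^{1/2}$. Their iterates are near the orbit of $x$ from time $-3T/2$ on, and by Lemma~\ref{l:pesin} they have appreciable speed at time $0$. By \eqref{e:nf}, their images contain a continuous family of disjoint graphs over $|u|\le\rho$, with $|w|\le\e^T$, one of which passes through $x$.

Let $w_\pm$ be the two extreme graphs. The corresponding segments avoid the disc of $\NN$ which contains $f^{-q}x$, so these graphs avoid $f^q(\NN)$. Finally, the set $\{|u|\le\rho,\ |w|\le\e^{3T}\}$ lies in $f^q(\NN)$, again by \eqref{e:nf}.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Let $f_0$ belong to the open set and let $r$ be large. The $C^2$-closure $\mathcal K$ of a small $C^{r+1}$-ball about $f_0$ satisfies the hypothesis of Proposition~\ref{p:sep}. We may assume that $\psi$ increases and that $\psi(t)/t$ decreases. Choose an increasing unbounded function $\varphi\geq r+2$ such that $\varphi(t)^2/t$ decreases and $\varphi(t)^2\psi(t)/t\to0$. Let $\varrho$ be a smooth function which equals $1$ on the unit disc and vanishes outside the disc of radius $2$. Put
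\[
f(x)=f_0(x)+\sum_{k\geq k_0}\sum_{\mathbf n\in\mathbb Z^2}e^{-k\varphi(k)}\,(\varrho\,\Pi_{k,\mathbf n})(e^kx-\mathbf n),
\]
where the $\Pi_{k,\mathbf n}$ are quadratic polynomial mappings with independent standard Gaussian coefficients. Almost surely $f$ is $C^\infty$. If $k_0$ is large, then $f\in\mathcal K$ with positive probability. We show that for almost every $f\in\mathcal K$ all cascades are non-degenerate.

We use the following fact. Fix a point $y$ and condition on a finite segment of its orbit. Suppose that $f^jy$ is at distance at least $e^{-D}$, $D\geq1$, from the other points of the segment. Condition also on the $2$-jets of $f$ at any of those other points. Then
\begin{equation}\label{e:gauss}
(Df,D^2f)(f^jy)\ \text{ is Gaussian, with covariance at least }\ e^{-CD\varphi(D)}.
\end{equation}
Indeed, exposing the orbit one point at a time leaves a Gaussian field. One independent summand, with $k\le D+k_0+4$, has an arbitrary $2$-jet at $f^jy$ and vanishes at the other points.

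Each event below depends on $m$ and on finitely many real parameters, and has exponentially small probability. There is room in all the exponents, so the parameters, including $b$, can be taken from a countable dense set. By the Borel--Cantelli lemma, almost surely each event occurs for only finitely many $m$. Fix such an $f\in\mathcal K$, a cascade, a scale and an admissible point $x$. Write $x_j=f^jx$.

\step{Step 1: a decomposition into blocks.}
Fix $T$. Let $D_j\geq1$ be minimal such that $|x_j-x_{j+i}|\geq e^{-D_j}$ for $0<|i|\le Tm$. Then $D_j\le\psi(2Tm)$, and only boundedly many $D_j$, $0\le j\le Tm$, lie below any given constant. Cut $[0,Tm]$ into consecutive blocks, where the block starting at $j$ has length $\lceil D_j\varphi(D_j)^2\rceil$. For the $k$-th block, let $L_k$ be its length, $D^{(k)}$ the value of $D$ at its start, and $B_k$ the derivative along it. Note that $L_k=o(m)$. We claim that
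\begin{equation}\label{e:blocks}
\sum_k\Big(\log^+\|B_k\|^{-1}+D^{(k)}\varphi(D^{(k)})\Big)=o(m).
\end{equation}

Put $D=D^{(k)}$. By the choice of $\varphi$, the first two derivatives of $f^{L_k}$ are $e^{o(D)}$ on the ball of radius $e^{-D}$ at the start of the block. Following the closest point of the orbit along the block, we get
\[
e^{-D^{(k+1)}}\le\big(\|B_k\|+e^{-D+o(D)}\big)e^{-D}.
\]
So, for large $D$, we always have $L_{k+1}\geq(1-o(1))L_k$, and we have $L_{k+1}\geq1.4L_k$ if $\|B_k\|<e^{-D/2}$. Summing $L_{k+1}-L_k$, we see that blocks of the latter kind have total length $o(m)$. Each of them contributes $O(L_k)$ to \eqref{e:blocks}, and each other block contributes $o(L_k)$. This proves the claim.

\step{Step 2: if $I_1,\dots,I_J$ are disjoint intervals of length $h$, then $\sum\lambda(I_i)\le6h$.}
We may assume that $I_i\subset[0,T]$. Take a point $y$ within $\e^h$ of $x$, in a grid with $O(\e^{-2h})$ points. The derivative along each $I_i$ has norm $\gtrsim\e^{h/2}$. Hence the orbit of $y$ has the same values $\lambda(I_i)$, and it also satisfies \eqref{e:blocks}.

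Now regard $y$ and the blocks as fixed and $f$ as random. Condition on the orbit, and on the derivatives at all times except the starting times of blocks. For a fixed matrix $B$ and vector $v$, \eqref{e:gauss} gives
\[
\mathbb E\,|B\,Df(f^jy)\,v|^{-1/2}\le e^{CD\varphi(D)}(\|B\||v|)^{-1/2}.
\]
Apply this to the blocks in the $I_i$, one after another. Suppose that the sum in \eqref{e:blocks}, with the first factor of each $B_k$ omitted, is at most $\eta m$. By Markov's inequality, the probability that the product of the $J$ norms is at most $\e^{5h}$ is then at most $\e^{5h/2}e^{C\eta m}$. There are at most $\eta m$ blocks, so the number of ways to choose them grows at an exponential rate which tends to $0$ with $\eta$. For small $\eta$, the total over all choices and all grid points is exponentially small. This proves Step 2.

Partitioning an interval and letting $h\to0$, we find that $\omega$ has unit speed. In a tree, a unit speed path which is not a geodesic contains a loop. For small $h$, every loop contains an interval of length $h$ with $\lambda\geq h/10$. Otherwise the distance from its initial point would grow by at least $h/10$ in each time step $h/2$. So there are at most $60$ disjoint loops, and $\omega$ is locally geodesic except at finitely many times.

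\step{Step 3: there is at most one such time.}
Let $t<t'$ be two of them. Choose $\tau>0$ so small that $x$ is regular on intervals of length $2\tau$ on either side of each. Choose $a>0$ less than $\lambda(t-\tau,t+\tau)$ and $\lambda(t'-\tau,t'+\tau)$, and let $\eta\ll a$. Take points spaced by $\e^a$ on horizontal and vertical lines spaced by $\e^\eta$. There are $O(\e^{-a-\eta})$ such points. The level curve of a leaf coordinate through $x(t-2\tau)$ meets one of the lines nearby. So, by \eqref{e:nf}, the orbit of some grid point follows that of $x$ within $\lesssim\e^a$ from time $t-\tau$ on.

For this orbit, the derivatives along the four intervals of length $\tau$ adjacent to $t$ and $t'$ have norm at least $\e^\eta$. The two products across $t$ and $t'$ have norm at most $\e^{a-\eta}$. At these two times $D\varphi(D)=o(m)$. By \eqref{e:gauss}, for a given grid point this has probability at most $\e^{2a-C\eta}$. The total probability is exponentially small, and Definition~\ref{d:nondeg}(1) follows.

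\step{Step 4: the second derivative.}
Suppose that (2) fails at a turn at time $t$. Choose a coordinate vector $v$ at $x(t-\tau)$ and a coordinate form $\ell$ at $x(t+\tau)$ whose images $v'$ and $\ell'$ at $x(t)$ are appreciable. For some $a\in(0,\tau)$, the first two derivatives of $\ell\circ f^{[2\tau]}$ in the direction $v$ are $\lesssim\e^a$. The same holds along the orbit of a point of the grid in Step 3. The first derivative is $\ell'Df\,v'$. The second is $\ell'D^2f(v',v')$ plus terms which do not involve $D^2f$ at that time. So the probability for each grid point is again at most $\e^{2a-C\eta}$. \qed

\section{Folds and critical points}\label{s:folds}

In this section and the next we prove Theorem~\ref{B} by contradiction. We assume that the cascade is non-degenerate, and that:

\smallskip
\noindent\textbf{(H)} For some integer $r\geq2$, every $C^\infty$ mapping which is $C^r$-close to $f$ has zero entropy.

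\smallskip
Put $a=1/(100r)$ and $A=5/a$.

\subsection{Overlaps}
Two different pieces $Q,Q'$ of the same level \emph{overlap to order $m$} if there are $x\in Q$, a continuum $K\subset Q'\cap B(x,b^m)$ and a unit linear form $\ell$ such that
\begin{equation}\label{e:over}
\dist(x,K)\le b^{Am},\qquad \ell(f^{2m}K-f^{2m}x)\supset[-b^{1.1m},b^{1.1m}].
\end{equation}
On the interval, disjoint pieces cannot do this. Our aim is to prove that here the order is bounded.

\begin{lem}\label{l:crit}
Let $Q\neq Q'$ be admissible pieces of the same level. Let $x\in Q$ be regular on $[0,\infty)$, and let $K\subset Q'$ be a continuum near $x$. Suppose that a leaf coordinate of order greater than $t$ satisfies $\xi(K)\supset\xi(x)+[-\e^t,\e^t]$. Then, for every $M$, some iterates of $Q$ and $Q'$ overlap to order at least $Mm$.
\end{lem}
\begin{proof}
Let $M>t$ be an integer, and pass to a leaf coordinate of much higher order. Take a subcontinuum of $K$ on which $\xi-\xi(x)$ has range exactly $[-\e^{1.05M},\e^{1.05M}]$. By \eqref{e:nf}, its image under $f^{[2AM]}$ satisfies the definition at order $Mm$.
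\end{proof}

\begin{lem}\label{l:seal}
There is $M_0$ with the following property. Let $K$ be a continuum in an admissible piece of level $n$, with $\nu(\diam K)<\infty$, whose points are regular on $[0,\infty)$. Then some $z\in K$ is $C$-good up to time $p_n/M_0$, with $C$ tame.
\end{lem}
\begin{proof}
Let $\delta=\chi/12$. We claim that if $k$ and $p_n/k$ are large, then every continuum in $X_n$ of diameter at least $e^{-\delta k}$ contains a point with $\|Df^k\|\geq e^{-2\delta k}$. Argue at the scale $k$, and take any point of the continuum. We are done unless it turns at a time $t\in(0,1)$. In that case it is regular in the past, so by Lemma~\ref{l:box} the continuum follows its strand, to any order, for a length $\gtrsim e^{-\delta k}$. At time $t$ it therefore contains a point with $|u|\gtrsim e^{-\delta k}$ in the fold chart. This proves the claim.

About such a point there is a subcontinuum of diameter $e^{-4\delta k}$ on which $\|Df^j\|\geq e^{-3\delta k}\geq e^{-\chi j}$ for $k/4\le j\le k$. Start with a multiple $k_1$ of $m$ such that $e^{-\delta k_1}\le\diam K$, and apply this for $k=k_1,4k_1,16k_1,\dots$, as long as $p_n/k$ is large. Let $z$ lie in the last subcontinuum. For $j\le k_1$, the norm $\|Df^j(z)\|$ is appreciable by regularity.
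\end{proof}

The next proposition is the main use of (H).

\begin{prop}\label{p:fold}
Let $Q\neq Q'$ be admissible pieces of the same finite level $N$. Suppose that $y\in Q$ turns at time $0$ with depth at least $1$, that $\dist(y,Q')\lesssim\e$, and that
\[
\nu\big(\diam\,(Q\cup Q')(-T)\big)<a\quad\text{for some }T\geq0.
\]
Then, for every $M$, there is an overlap of order at least $Mm$ at some level at most $N$.
\end{prop}
\begin{proof}
We assume that the conclusion fails and construct a horseshoe. Increasing $T$ preserves the hypothesis, so let $T\geq10$. Use a fold chart of order $3T$ at $y$, and put $\sigma=\e^{1/10}$. Lemma~\ref{l:box} gives a box $\BB$ over $|u|\le\e^{2a}$, with $\e^{3/4}\le\pm w_\pm\le\e^{1/4}$. Note that $\e^{1/4}\ll\sigma^2$.

\step{Step 1: a tiny piece at the fold.}
Both $Q$ and $Q'$ meet $\mathcal T=\BB\cap\{|u|\le\sigma\}$. Let $n+1\le N$ be the first level at which two pieces meet $\mathcal T$, and put $p=p_n$. By (S), $p/m\to\infty$. These two pieces $R,R'$ lie in one piece $P$ of level $n$. They are interchanged by $f^p$, and their union contains $Q\cup Q'$.

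Since $\diam P(-T)\geq\e^a$, Lemma~\ref{l:box} at $y(-T)$ shows that $P$ contains a continuum $K\subset\BB$ joining $y$ to a vertical side. Thus $\xi(K)\supset[\e^{1/4},\e^{4a}/2]$. A point of $\BB\setminus\mathcal T$ with $|u|\le\e^{5a/2}$ has $\xi\in[\sigma^2/2,2\e^{5a}]$. So by Lemma~\ref{l:crit},
\begin{equation}\label{e:alone}
P\text{ is the only piece of level $n$ which meets }\BB\cap\{|u|\le\e^{5a/2}\}.
\end{equation}
If both $R$ and $R'$ left $\BB\cap\{|u|<2\sigma\}$, then each would contain a continuum on which $\xi$ covers $[2\sigma^2,3\sigma^2]$. Lemma~\ref{l:crit} excludes this as well. So we may assume that
\[
R\subset\BB\cap\{|u|<2\sigma\}.
\]
Choose $x_1\in R$ and $x_2\in R'\cap\mathcal T$, and put $Z=R\cup\{x_2\}$.

\step{Step 2: the lower strand.}
The orbits of $x_1$ and $x_2$ are near that of $y$ from time $-1/20$ on. So they turn at time $0$ and are regular in the past. Their strands of order $3T$ are graphs $w=\Gamma_i(u)$ in $\BB$. By Lemma~\ref{l:box}, $R$ lies within $\e^{T+1}$ of $\Gamma_1$, and hence $\diam R(-T)\lesssim\sigma$. If the two graphs intersect, then the two orbits are near at time $-3T$, so the graphs agree up to $\lesssim\e^{3T}$. In any case, one of them, say $\Gamma$, through $x\in\{x_1,x_2\}$, satisfies
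\begin{equation}\label{e:above}
Z\subset\{w\geq\Gamma(u)-2\e^{T+1}\}.
\end{equation}

At $x(-T)$ use the tame chart $(u,w')$ obtained by pulling back $(u,\e^{-T}(w-\Gamma(u)))$. Let $\BB'$ be a box there, given by Lemma~\ref{l:box}, over $|u|\le\e^{2a}$ and with $|w'|\le\e$. Put $p'=p-\lfloor Tm\rfloor$. The set $f^{p'}(Z)$ consists of $R'(-T)$ and one point of $R(-T)$. It meets $\BB'\cap\{|u|\le2\sigma\}$, whichever of the two points $x$ is, and its diameter is at least $\e^a/2$. So there are $z_1,z_2\in Z$ with
\[
f^{p'}z_1\in\BB'\cap\{|u|\le2\sigma\},\qquad f^{p'}z_2\notin\BB'.
\]

\step{Step 3: an arch over $Z$.}
Apply Lemma~\ref{l:seal} to a subcontinuum of $K$ on which $|u|$ runs from $3\sigma$ to $4\sigma$. The stable curve of the resulting point $z$ has appreciable length. Since it is contracted, it follows the parabola $w=\xi(z)-u^2$ with an error less than $\e$. Let $S$ be its part over $|u|\le5\sigma$. This is an arch which passes above $Z$, and whose two legs cross $\BB$.

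For $j\le p/M_0$ the length of $f^jS$ is $\lesssim\sigma\beta^{j/2}$, and from then until time $p$ it grows by a factor $e^{o(p)}$. Hence $f^jS$ stays within $\lesssim\sigma$ of $f^jP$ for $j\le p$, and $\diam f^{p'}S\le\sigma^2$.

\step{Step 4: the perturbation.}
Let $s\in\{\pm10\sigma,\pm30\sigma\}$. In the chart $(u,w')$, let $\theta$ be the translation by $(-s,-\sigma)$ on the ball of radius $100\sigma$, cut off inside the ball of radius $\e^{3a}$. Its $C^r$ distance from the identity is $\lesssim\sigma\e^{-3ar}$, which is small. Put $g=f\circ\theta$.

The image under $f^{[T]}$ of the ball of radius $2\e^{3a}$ contains $x$ and cannot cross the top or bottom of $\BB$. By \eqref{e:alone}, this ball meets no piece of level $n$ other than $P(-T)$. Therefore
\[
g^{p'}=f^{p'}\quad\text{on }Z\cup S.
\]
By (S), no point near $x(-T)$ comes back near it within $O(m)$ steps. So $g^{[T]}=f^{[T]}\circ\theta$ on $\BB'$, and the conclusion of Lemma~\ref{l:box} for $\BB'$ remains true for $g$. As $g$ traps $\NN$, the top and bottom of $\BB'$ are disjoint from $g^{p'}(\NN)$.

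Join $z_1$ to $z_2$ by a path near $y$, and consider its image under $g^{p'}$. For $3\sigma\le t\le50\sigma$, count modulo $2$ its intersections with the segments $\BB'\cap\{u=t\}$ and $\BB'\cap\{u=-t\}$. The two numbers add up to $1$. They depend neither on $t$ nor on the path. They do not depend on $s$ either, since the preceding paragraph applies throughout a deformation of $\theta$ to the identity. Choose the sign of $s$ for which the number is $1$. Then choose $|s|$ so that $f^{p'}S$ misses
\[
\mathcal W=\BB'\cap\{|u-s|\le5\sigma\}.
\]

\step{Step 5: the horseshoe.}
Let $\gamma$ be an arc which crosses $\mathcal W$ from one vertical side to the other. The arc $g^{[T]}\gamma$ runs from $u=-5\sigma$ to $u=5\sigma$, within $\e^{T+1}$ of the graph $w=\Gamma(u)-\sigma\e^T$. By \eqref{e:above} it passes below $Z$. So a subarc of it and a subarc of $S$ bound a Jordan disc with $Z$ in its interior. Let $\Delta$ be the image of this disc under $g^{p'}$.

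By Step 4, the interior of $\Delta$ contains an arc crossing $\mathcal W$, while $\Delta$ avoids the top and bottom of $\mathcal W$. Hence $\partial\Delta$ contains two disjoint arcs crossing $\mathcal W$, one above that arc and one below. They miss $f^{p'}S$, so they lie in $g^p\gamma$. By induction, $g^{kp}\gamma$ contains $2^k$ disjoint crossing arcs. By \cite{Yo}, $g$ has positive entropy, which contradicts (H).
\end{proof}

\begin{prop}\label{p:bounded}
The orders of overlaps are bounded.
\end{prop}
\begin{proof}
For each $N$, let $m$ be the largest order of an overlap at a level at most $N$. This is finite, because disjoint pieces are a positive distance apart. Suppose that $m\to\infty$, and use it as a scale. Let $x$ and $K$ be as in \eqref{e:over}, and let $x'\in K$ be within $\e^A$ of $x$. Let $n\le N$ be the first level at which $x$ and $K$ lie in different pieces. Then $n\to\infty$.

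\step{Case 1: $p_n=O(m)$.}
Choose $\NN$ so that the proportion of unfenced points in (P) is much smaller than $\min\{1,m/p_n\}$. Apply Lemma~\ref{l:leaf} in the disc $U$ of $\NN$ which contains $x$. The curve $W^s_U(z)$ meets the segment $[x,x']$. For some $j\in[m/2,m]$ the point $f^jz$ is fenced for all time. Its stable curve $S$ then contains $f^jW^s_U(z)$, and so passes within $\lesssim\e^A$ of $f^jx$.

The set $f^jK$ lies in a ball about $f^jx$ of radius $\lesssim\e$. On this ball the function $\ell(f^{2m-j}(\cdot)-f^{2m}x)$ is affine up to $\lesssim\e^2$, and it is $\lesssim\e^{1.4}$ along $S$. So $S$ separates the points where it equals $\e^{1.1}$ from those where it equals $-\e^{1.1}$. Hence $K$ meets the stable manifold of $z$. This is impossible, because $z\notin X_n$.

\step{Case 2: $p_n/m\to\infty$, and $x$ does not turn after time $1$.}
Let $\xi$ be a leaf coordinate of high order at $x(1)$, which vanishes there. By \eqref{e:nf}, the function $\ell(f^{[1]}(\cdot)-x(2))$ equals a tame multiple of $\xi$ on $K(1)$, up to $\lesssim\e^2$. So $\xi(K(1))\supset[-\e^{1.2},\e^{1.2}]$, and Lemma~\ref{l:crit} contradicts the maximality of $m$.

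\step{Case 3: $p_n/m\to\infty$, and $x$ turns at a time $t>1$.}
Then $x'$ also turns at time $t$, so it is regular in the past. By Lemma~\ref{l:box} and \eqref{e:over}, $K$ follows the strand of $x'$, to any order, for a length $\e^{1.2}$ on both sides. If the depth at $x'(t)$ is less than $A/4$, then in the fold chart $\xi(K(t))$ contains $\xi(x(t))+[-\e^{A/2+1},\e^{A/2+1}]$, and Lemma~\ref{l:crit} applies. Otherwise Proposition~\ref{p:fold} applies to $y=x'(t)$ at the scale $Am/4$, since $\nu(\diam K)\le1.1<aA/4$. Either way we contradict maximality.
\end{proof}

Multiplying the scale by a constant, we obtain the following from the last two propositions. For fibres, apply them at a high finite level.

\begin{cor}\label{c:past}
Let $Q\neq Q'$ be admissible pieces of the same level. If $y\in Q$ turns at time $0$ and $Q'$ passes near $y$, then $(Q\cup Q')(-T)$ has small diameter for every $T\geq0$.
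\end{cor}

\subsection{The critical set}
A point $x$ is \emph{$k$-critical} if some unit vector $v$ satisfies $|Df^j(x)v|^2\le|\det Df^j(x)|$ for $|j|\le k$. Following \cite{PRH,CP2}, let $\Crit$ be the compact set of $\infty$-critical points in $\Lambda$.

\begin{lem}\label{l:finite}
Only finitely many fibres meet $\Crit$. If a point $y$ of an admissible piece $Q$ turns at time $t$, then for some $j=tm+o(m)$, either $f^jQ$ meets $\Crit$ or $f^jy$ is near $\Crit$.
\end{lem}
\begin{proof}
After rescaling, $\log(|Df^jv|^2/|\det Df^j|)$ converges to a Busemann function along the path $\omega$. Suppose that an admissible point is $k$-critical, with $k/m\to\infty$. Then this function has its maximum at time $0$, so it decreases along both geodesic rays of $\omega$. The rays therefore coincide, and the point turns at time $0$ with infinite depth.

Two such points, in different admissible pieces, cannot be at a distance with $\nu=1$. Indeed, by Corollary~\ref{c:past} they would be near at time $-2$. Their strands would then agree up to $\lesssim\e^2$, and both points would lie within $\lesssim\e^2$ of the origin of the fold chart. If infinitely many fibres met $\Crit$, we could find such a pair, using its distance to define the scale. This proves the first statement.

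Now let $y$ turn at time $t$, and let $v$ be a most contracted vector of $Df^{[1]}$ at $y(t)$. The corresponding Busemann function has a strict local maximum at $t$. So $f^jy$ is $cm$-critical for some $j=tm+o(m)$. By compactness, $\dist(f^jy,\Crit)=b^{m'}$ with $m'\to\infty$. If this distance is not small, then $m/m'\to\infty$. If in addition $f^jQ$ misses $\Crit$, we have a forbidden pair at the scale $m'$.
\end{proof}

\section{The boundary of chaos}\label{s:chaos}

\subsection{Return maps}
Let $\kappa$ be the number of fibres meeting $\Crit$, and let $2^k>3\kappa+1$. Each piece of level $n$ contains at least two pieces of level $n+k$ whose iterates $f^j$, $|j|\le p_n$, miss $\Crit$. So, with $d=4^k$, there are uncountably many fibres $W=\bigcap P_n$, where $P_n$ is a piece of level $n$, such that for all large $n$
\[
f^j(P_n)\cap\Crit=\emptyset\qquad\text{for }|j|\le p_n/d.
\]
For these, Lemma~\ref{l:finite} and (S) give:

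\smallskip
\noindent\textbf{(R)} If $P_N$ is admissible, none of its points turns. At the scale $p_n$, no point of $\Lambda\cap P_n$ turns in $(-1/d,1/d)$.

\smallskip
Suppose that such a fibre is not a point. By Lemma~\ref{l:box} it contains a small continuum which follows a strand. By Lemma~\ref{l:crit} and Proposition~\ref{p:bounded}, a point in the middle of this continuum is not accumulated by other fibres. Only countably many fibres have non-empty interior in $\Lambda$. So we can, and do, choose $W$ to be a point $x_*$. Put $F_n=f^{p_n}$. Statements about level $n$ refer to the scale $m=p_n$.

\begin{lem}\label{l:graph}
There are linear coordinates $(u,w)$ and $c>0$ such that, for large $n$, the piece $P_n$ lies within $e^{-cp_n}$ of a smooth graph $\Gamma_n$ over the $u$-axis, with slope less than $1$. Near each point of $\Lambda\cap P_n$, this graph is tame and agrees with a strand up to $e^{-cp_n}$.
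\end{lem}
\begin{proof}
By (R), for each $\eta>0$ there is $M(\eta)$ such that
\[
\|Df^{2j}(f^{-j}y)\|\geq e^{-\eta j}\qquad\text{for }y\in P_N\text{ and }M(\eta)\le j\le p_N/M(\eta).
\]
Let $s$ be a large constant and $q=p_{n-s}$. For $y\in P_n$, put $y'=f^{-q}y\in P_{n-s}$. Use the estimate at $y'$ with $\eta=\chi/2$, and then at $y$ with $j=q$ and $\eta=\chi/(4M(\chi/2))$. We find that $y'$ is $C$-good up to time $q$, with $C$ independent of $y$ and $n$.

For $j\le q$, the most contracted directions of $Df^j(y')$ converge at a uniform exponential rate, and so do the images at $y$ of the most expanded directions of $Df^j(f^{-j}y)$. Since $P_n$ shrinks to $x_*$, they end up close to two fixed directions $E^s$ and $E^c$. Take $E^c$ as the $u$-axis, and let $\alpha$ be the line through $x_*$ orthogonal to $E^s$.

The stable curve of $y'$ meets $\alpha$ at a point whose image under $f^q$ is within $C\beta^{q/2}$ of $y$. On the $\beta^{q/8}$-neighbourhood of this point in $\alpha$, the mapping $f^q$ has speed at least $e^{-2\chi q}$, and the direction of the image is close to $E^c$. The stable curves of two sufficiently close points stay $\beta^{q/4}$-close, as in Step 2 of Proposition~\ref{p:sep}. Since $P_n$ is connected, these neighbourhoods fill an interval. Let $\Gamma_n$ be its image.

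When $y\in\Lambda$, the speed is appreciable by (R), and we use a neighbourhood of appreciable size instead. The last statement then follows from \eqref{e:nf}, applied to the last $q/2$ iterates.
\end{proof}

Define
\[
g_n=u\circ F_n\circ(u|_{\Gamma_n})^{-1},\qquad \Lambda_n=u(\Lambda\cap P_n).
\]
We decrease the constant $c$ when necessary.

\begin{lem}\label{l:return}
The mappings $g_n$ have the following properties.
\begin{enumerate}
\item $g_n$ is tame near $\Lambda_n$, and $u\circ F_n=g_n\circ u+O(e^{-cp_n})$ on $P_n$. Near $\Lambda_{n+1}$ we have $g_{n+1}=g_n^2+O(e^{-cp_n})$ in every $C^k$ norm.
\item $|g_n'|+|g_n''|$ is appreciable on $\Lambda_n$. For $x\in\Lambda\cap P_n$, the derivative $g_n'(u(x))$ is small if and only if $x$ turns in $(0,1)$.
\item The convex hulls of $\Lambda_{n+1}$ and $\Lambda_n\setminus\Lambda_{n+1}$ are an appreciable distance apart.
\item If $t,t'\in\Lambda_{n+1}$, $g_n(t)$ is near $g_n(t')$, and $g_n'(g_n(t))$ is small, then $t$ is near $t'$.
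\end{enumerate}
\end{lem}
\begin{proof}
By (R) and \eqref{e:nf}, $F_n$ maps points near $\Lambda\cap P_n$ to within $e^{-cp_n}$ of $\Gamma_n$. Near $\Lambda\cap P_{n+1}$, the graphs $\Gamma_n$ and $\Gamma_{n+1}$ agree up to $e^{-cp_n}$. This gives (1) in the $C^0$ norm, and interpolation gives the other norms. Statement (2) is non-degeneracy.

Let $R,R'$ be the pieces of level $n+1$ in $P_n$. By (S) and Lemma~\ref{l:graph}, $u(\Lambda\cap R)$ is an appreciable distance from the interval $u(R')$, and vice versa. This gives (3).

In (4), write $t=u(x)$ and $t'=u(x')$. Then $x$ turns in $(1,2)$, and $x'$ is near $x$ from time $1$ on. If they lie in different fibres, Corollary~\ref{c:past} applies. Suppose that they lie in one fibre $V$ and are not near. By the mean value theorem, $g_n'$ is small somewhere in $u(V)$, so a point of $V$ turns in $(0,1)$. As $V$ is not small, Lemma~\ref{l:finite} and Corollary~\ref{c:past} show that iterates of $V$ meet $\Crit$ at both turns. By (R), these iterates are at least $p_n/d$ steps apart. For large $n$ this is impossible, since only finitely many fibres meet $\Crit$ and none is periodic.
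\end{proof}

\subsection{The interval model}

\begin{prop}\label{p:model}
For $n\geq n_0$ there are $C^\infty$ functions $G_n$, defined on appreciable neighbourhoods of $\Lambda_n$, such that $\|G_n-g_n\|_{C^k}=O(e^{-cp_n})$ for every $k$, and
\[
G_{n+1}=G_n^2\quad\text{on an appreciable neighbourhood of }\Lambda_{n+1}.
\]
\end{prop}
\begin{proof}
Write $g=g_n$. Suppose that $h$ satisfies $\|h-g^2\|_{C^2}\le e^{-cp_n/2}$ on a given appreciable neighbourhood of $\Lambda_{n+1}$. We construct a square root of $h$ close to $g$.

Let $Z=\{t\in\Lambda_{n+1}:|g'(g(t))|\le\rho\}$. If $\rho$ is small, then $g'$ is appreciable on $Z$, by Lemma~\ref{l:return}(2) at level $n+1$. Moreover, by Lemma~\ref{l:return}(4), $g$ is injective on the $\rho$-neighbourhood of $Z$. So for some appreciable $\rho$, the mapping $g$ has a tame inverse on the image of that neighbourhood. Cut off the difference $h\circ g^{-1}-g$ there, and add it to $g$. We obtain $g^\flat$ with $g^\flat\circ g=h$ on an appreciable neighbourhood of $Z$.

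Around $\Lambda_{n+1}\setminus Z$ we have $|(g^\flat)'\circ g|\geq\rho/2$. So the equation $g^\flat\circ g^\sharp=h$ has a unique solution $g^\sharp$ close to $g$ there. By uniqueness it extends by $g^\sharp=g$ around $Z$. Using Lemma~\ref{l:return}(3) and tame cut-off functions, define $\hat g$ to be $g^\sharp$ around $\Lambda_{n+1}$, $g^\flat$ around $\Lambda_n\setminus\Lambda_{n+1}$, and $g$ elsewhere. Then $\hat g^2=h$ on an appreciable neighbourhood of $\Lambda_{n+1}$ which does not depend on $h$. The usual estimates for compositions and implicit functions are linear in the highest norm, so
\[
\|\hat g-g\|_{C^k}\le e^{o(p_n)}\|h-g^2\|_{C^k}.
\]

Start with $g_N$ and take square roots down to level $n_0$. Let $E_n$ be the $C^k$ distance from $g_n$ of the function obtained at level $n$. Then $E_N=0$ and $E_n\le e^{o(p_n)}(E_{n+1}+e^{-cp_n})$. Hence
\[
E_n\le\sum_{i\geq n}e^{-cp_i+o(p_i)},
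\]
uniformly in $N$. For $k=2$ and large $n_0$, this justifies each step. Now let $N\to\infty$ along a subsequence.
\end{proof}

Put $G=G_{n_0}$ and $F=F_{n_0}$. For $x\in\Lambda\cap P_{n_0}$, let $j_n\geq0$ be minimal with $F^{-j_n}x\in P_n$, and define
\[
H(x)=\lim_{n\to\infty}G^{j_n}\big(u(F^{-j_n}x)\big).
\]
Here $G^{j_n}$ is a composition of distinct mappings $G_i$ with $i<n$, so it is tame. By Lemma~\ref{l:return}(1), the intermediate points lie in the domains of the $G_i$, and consecutive terms differ by $O(e^{-cp_n})$. Thus $H$ is continuous and
\begin{equation}\label{e:H}
H\circ F=G\circ H,\qquad H=u+O(e^{-cp_n})\ \text{ on }\Lambda\cap P_n.
\end{equation}
More generally, along the image of $H$, an orbit segment of length at most $2^{n-n_0}$ is a composition in which each $G_i$, $i\le n$, occurs at most twice. So the corresponding iterate of $G$ is tame.

\begin{lem}\label{l:solenoid}
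After increasing $n_0$, we can take $G$ to be a $C^\infty$ interval mapping with non-flat critical points, which is infinitely renormalizable with period doubling combinatorics. Its solenoidal attractor is $\Sigma=H(\Lambda\cap P_{n_0})$, and the critical points in $\Sigma$ are quadratic.
\end{lem}
\begin{proof}
By Lemma~\ref{l:return}(2), $G$ has finitely many critical points around the image of $H$, all quadratic. For a piece $Q\subset P_{n_0}$, let $I(Q)$ be the convex hull of $H(\Lambda\cap Q)$. Limits of pieces of increasing level are continua in $\Lambda$, so at high levels these intervals lie in any given neighbourhood of the image of $H$.

\step{Claim.} At high levels, every critical point of $G$ in $I(Q)$ belongs to $H(\Lambda\cap Q)$.

\smallskip
If not, one critical point $t_0$ fails this for a sequence of pieces $Q$, which we may assume converges to a continuum in $\Lambda$. This continuum contains a point $\zeta$ with $H(\zeta)=t_0$. So $\zeta\notin Q$ and $\dist(\zeta,Q)\to0$. Choose the scale with $\e=\dist(\zeta,Q)$. By (S), $Q$ is admissible.

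For any $n$ with $p_n$ comparable to $m$, let $j$ be minimal with $\zeta_0=F^{-j}\zeta\in P_n$. Then $G_n'(H(\zeta_0))=0$, so $\zeta$ turns within $p_n$ steps of time $0$, by Lemma~\ref{l:return}(2). Since $p_n/m$ can be arbitrarily small, $\zeta$ turns at time $0$.

Now take $p_n/m$ so large that $e^{-cp_n}\le\e^2$. By Corollary~\ref{c:past}, all of $Q_0=F^{-j}Q$ is near $\zeta_0$, and so $Q_0\subset P_n$. Also $\dist(\zeta_0,Q_0)\gtrsim\e$. By Lemma~\ref{l:graph}, the interval $u(Q_0)$ is at distance $\gtrsim\e$ from $u(\zeta_0)$. By \eqref{e:H}, $H(\Lambda\cap Q_0)$ lies on one side of $H(\zeta_0)$. Finally, $G_n''(H(\zeta_0))$ is appreciable, and it is a tame multiple of the square of $(G^j)'(H(\zeta_0))$. So $G^j$ is monotone near $H(\zeta_0)$, and $H(\Lambda\cap Q)$ lies strictly on one side of $t_0$. This contradiction proves the claim.

\smallskip
It follows that $G(I(Q))=I(FQ)$ at all levels $n\geq n_1$. So $I(P_n)$ is a periodic interval, and its return map interchanges $I(P_{n+1})$ and $I(F_nP_{n+1})$. These are disjoint, by Lemma~\ref{l:return}(3) and \eqref{e:H}. Replace $n_0$ by $n_1$, and $G$ by its return map to $I(P_{n_1})$. This mapping has non-flat critical points, and hence no wandering intervals \cite{dMvS}. So the cycles of periodic intervals shrink to $\Sigma$.
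\end{proof}

\subsection{Boundary of chaos for interval mappings}
We need a quantitative form of one half of \cite[Theorem C]{CT}.

\begin{prop}\label{p:1d}
Let $G$ and $\Sigma$ be as in Lemma~\ref{l:solenoid}, and let $k\in\mathbb N$. There is $E>1$ such that, for a sequence $\delta\to0$, one can find a $C^\infty$ mapping $\tilde G$ with $\|\tilde G-G\|_{C^k}\le\delta$, disjoint compact intervals $J_0,J_1$, and $q\in\mathbb N$ with the following property. The $\delta^E$-pseudo-orbits of $\tilde G$ of length $q$ which start in $J_0\cup J_1$ stay within $\delta^{1/E}$ of $\Sigma$. Those which start at the two endpoints of $J_i$ end on opposite sides of $J_0\cup J_1$.
\end{prop}

For large $n$, consider the restrictive intervals of level $n$ about the critical points in $\Sigma$. The first entry maps between them, affinely rescaled, form a cyclic chain $R^nG$ of unimodal mappings, called an \emph{extended map} in \cite{Sm3}. We use the real bounds \cite{Sm1,Sh,ST}:
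\begin{itemize}
\item $\Sigma$ has bounded geometry, and the intervals in the cycle of level $n$ have lengths between $C^{-n}$ and $C\vartheta^n$, where $\vartheta<1$;
\item the rescaled iterates between these intervals, within one period, are bounded in every $C^l$ norm, uniformly in $n$;
\item the $C^l$ limit points of $R^nG$ form a compact set of analytic extended maps.
\end{itemize}

\begin{thm}[\cite{Sm2,Sm3}]\label{t:smania}
Fix the number of critical points, all quadratic, and a bound on the renormalization periods. There is a compact set $\Omega$ of analytic extended maps on which $R$ is conjugate to the full two-sided shift on the combinatorial types. It contains every compact set $\mathcal L$ of analytic extended maps of these types with $R(\mathcal L)=\mathcal L$. An iterate of $R$ extends to a compact analytic operator on a neighbourhood of $\Omega$ in a Banach space of holomorphic mappings, and $\Omega$ is a hyperbolic set for this operator.
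\end{thm}

\begin{proof}[Proof of Proposition~\ref{p:1d}]
Allow relative periods two and three. Then $R^nG\to\Omega$ in every $C^l$ norm.

\step{Step 1: analytic approximation.}
The argument is in the spirit of \cite{dFdMP}. Fix a large $K$. Let $\Phi$ be close to $\Omega$ in the Banach space, and let $\Phi+v$ be a smooth extended map with $\|v\|_{C^l}$ sufficiently small. On each interval in its cycle of level $j$, replace $v$ by its Taylor polynomial of degree $l-1$, centred at the critical point when there is one. The $j$-th renormalization $\Phi'$ of this piecewise analytic mapping is analytic, and
\[
\|\Phi'-R^j\Phi\|\le C_{j,l}\|v\|_{C^l}.
\]
After rescaling, each Taylor remainder has $C^l$ norm at most $C_l(C\vartheta^l)^j\|v\|_{C^l}$. There are $O(2^j)$ remainders, and the analytic partial compositions are bounded in $C^{l+1}$. Hence
\[
\|R^j(\Phi+v)-\Phi'\|_{C^l}\le C_l(C\vartheta^l)^j\|v\|_{C^l},
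\]
with $C$ independent of $l$. Choose $l\geq k$, and then $j$, so that this factor is less than $K^{-j}$ and $R^j$ is an iterate of the operator in Theorem~\ref{t:smania}.

Start at a high level, with $\Phi\in\Omega$, and repeat this construction. We obtain analytic extended maps $\Phi_n$, for all large $n\in j\mathbb N$, with
\[
\|R^nG-\Phi_n\|_{C^k}+\|R^j\Phi_n-\Phi_{n+j}\|\le CK^{-n}.
\]
The construction can be continued indefinitely. Indeed, the $\Phi_n$ lie in a compact subset of the Banach space and are close to $\Omega$ on the real line, so they are close to $\Omega$ in the Banach norm.

\step{Step 2: shadowing.}
A mapping in $\Omega$ whose first renormalization has relative period three has a horseshoe. By compactness, all mappings in a neighbourhood $\mathcal V$ of this part of $\Omega$ have horseshoes of bounded period, with uniform margins.

Follow the pseudo-orbit $\Phi_n,\Phi_{n+j},\dots$ up to level $Mn$, where $M$ is a large constant. Then jump, by at most a small fixed amount, to a point of $\Omega$ whose combinatorics has relative period three after a bounded number of steps, and follow its orbit. Such a point exists because $R|_\Omega$ is a full shift. By hyperbolicity, this pseudo-orbit is shadowed by the orbit of some $\tilde\Phi$, which reaches $\mathcal V$ at a level $N=O(n)$. The effect of the jump decays exponentially backwards in time. So $\|\tilde\Phi-\Phi_n\|\le CK^{-n}$ if $M$ is large.

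\step{Step 3: lifting.}
Change $G$ inside the critical intervals of level $n$, so that the rescaled first entry maps equal $\tilde\Phi$ outside fixed small neighbourhoods of the endpoints. The deeper cycles of $\tilde\Phi$ avoid these neighbourhoods. By the real bounds, the new mapping satisfies $\|\tilde G-G\|_{C^k}\le C_k^nK^{-n}$. This is less than $\delta=e^{-n}$ if $K$ is large.

The horseshoe at level $N$ gives $J_0$, $J_1$ and $q$. Its orbits lie in the cycle of level $n$, hence within $C\vartheta^n$ of $\Sigma$. Each level is obtained from the previous one by a bounded number of compositions of uniformly Lipschitz mappings and a bounded rescaling. So a $\delta^E$-pseudo-orbit of $\tilde G$ gives a $C^N\delta^E$-pseudo-orbit at level $N$. For large $E$ this error is within the margins.
\end{proof}

\subsection{Boundary of chaos for diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{B}]
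If the theorem fails, then (H) holds, and we have the model $G$. Apply Proposition~\ref{p:1d} with $k=r+3$. Fix $\eta>0$ with $8\eta E<c$, and choose $n$ with $e^{-2\eta p_n}\le\delta\le e^{-\eta p_n}$. We work at the scale $p_n$, where $\delta$ is small. Put $\Sigma_n=H(\Lambda\cap P_n)$ and $\tilde G_n=\tilde G^{2^{n-n_0}}$. Then $\tilde G_n-G_n$ is small in $C^k$ near $\Sigma_n$.

By bounded geometry, two points of $\Sigma$ are near exactly when they lie in a common periodic interval whose level is at least a positive multiple of $p_n$. This relation is preserved by all forward and backward iterates of $G|_\Sigma$. By the real bounds, $G_n'$ can be small at a point of $\Sigma_n$ only if its orbit passes near a critical point of $G$. Such a point is therefore near one of the critical points of $G_n$ in $\Sigma_n$. These critical points are not near one another, by Lemma~\ref{l:return}(2), and hence neither are their critical values.

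So there is a diffeomorphism $h_1$, at a small $C^k$ distance from the identity, which sends these critical values to the corresponding ones of $\tilde G_n$. By the Morse lemma and the implicit function theorem, $\tilde G_n=h_1\circ G_n\circ h_2$ near $\Sigma_n$, where $h_2$ is at a small $C^r$ distance from the identity. With $h=h_2\circ h_1$, we have
\[
h_2\circ\tilde G_n\circ h_2^{-1}=h\circ G_n\qquad\text{near }\Sigma_n.
\]

Write $\Gamma_n$ as $w=\gamma_n(u)$, and define
\[
\theta(u,w)=\big(h(u),\ w-\gamma_n(u)+\gamma_n(h(u))\big)
\]
near $\Lambda\cap P_n$. By (S), we can cut $\theta$ off at an appreciable distance so that it is the identity near the rest of $\Lambda$. Then $g=\theta\circ f$ is $C^\infty$, and its $C^r$ distance from $f$ is small. If $z$ is near $\Lambda\cap P_n$ and within $e^{-cp_n}$ of $\Gamma_n$, then so is $g^{p_n}z=\theta(F_nz)$, and
\[
u(g^{p_n}z)=h\circ G_n(u(z))+O(e^{-cp_n/2}).
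\]
Thus $h_2^{-1}\circ u$ sends these orbits of $g^{p_n}$ to $\delta^E$-pseudo-orbits of $\tilde G_n$. Filling in the intermediate iterates gives $\delta^E$-pseudo-orbits of $\tilde G$.

Given $t\in J_0$, iterate it by $\tilde G$ until it is near $\Sigma_n$, apply $h_2$, lift the result to $\Gamma_n$, and then iterate by $g$. We obtain a pseudo-orbit which starts at $t$ and depends continuously on $t$. By Proposition~\ref{p:1d}, it stays near $\Sigma$ as long as it returns to $J_0\cup J_1$ at the times $q,2q,\dots$. By the intermediate value theorem, every finite itinerary in $\{J_0,J_1\}$ occurs. Each of these returns is one of finitely many continuous functions of a point on the orbit of $g$. So $g$ has $2^l$ orbits which are separated by a fixed distance in time $O(l)$, and its entropy is positive. This contradicts (H).
\end{proof}

\begin{thebibliography}{CLPY3}

\bibitem[BC]{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).

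\bibitem[BGW]{BGW} C. Bonatti, S. Gan and L. Wen, \emph{On the existence of non-trivial homoclinic classes}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[CT]{CT} T. Clark and S. Trejo, \emph{The boundary of chaos for interval mappings}, arXiv:1903.06556.

\bibitem[CEK]{CEK} P. Collet, J.-P. Eckmann and H. Koch, \emph{Period doubling bifurcations for families of maps on $\mathbb R^n$}, J. Stat. Phys. 25 (1981).

\bibitem[Cr]{Cr} S. Crovisier, \emph{Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems}, Ann. of Math. 172 (2010).

\bibitem[CLPY1]{CLPY1} S. Crovisier, M. Lyubich, E. Pujals and J. Yang, \emph{Renormalization of unicritical diffeomorphisms of the disk}, arXiv:2401.13559.

\bibitem[CLPY2]{CLPY2} S. Crovisier, M. Lyubich, E. Pujals and J. Yang, \emph{Quantitative estimates on invariant manifolds for surface diffeomorphisms}, arXiv:2411.13286.

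\bibitem[CLPY3]{CLPY3} S. Crovisier, M. Lyubich, E. Pujals and J. Yang, \emph{A priori bounds for H\'enon-like renormalization}, arXiv:2411.13624.

\bibitem[CP1]{CP1} S. Crovisier and E. Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. 93 (2018).

\bibitem[CP2]{CP2} S. Crovisier and E. Pujals, \emph{Critical set for surface diffeomorphisms revisited}, arXiv:2601.08208.

\bibitem[CPT]{CPT} S. Crovisier, E. Pujals and C. Tresser, \emph{Mildly dissipative diffeomorphisms of the disk with zero entropy}, Acta Math. 232 (2024).

\bibitem[dCLM]{dCLM} A. de Carvalho, M. Lyubich and M. Martens, \emph{Renormalization in the H\'enon family, I: universality but non-rigidity}, J. Stat. Phys. 121 (2005).

\bibitem[dFdMP]{dFdMP} E. de Faria, W. de Melo and A. Pinto, \emph{Global hyperbolicity of renormalization for $C^r$ unimodal mappings}, Ann. of Math. 164 (2006).

\bibitem[dMvS]{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

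\bibitem[GST]{GST} J.-M. Gambaudo, S. van Strien and C. Tresser, \emph{H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources}, Nonlinearity 2 (1989).

\bibitem[KH]{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[KSS]{KSS} O. Kozlovski, W. Shen and S. van Strien, \emph{Density of hyperbolicity in dimension one}, Ann. of Math. 166 (2007).

\bibitem[Pa]{Pa} J. Palis, \emph{A global perspective for non-conservative dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).

\bibitem[PRH]{PRH} E. Pujals and F. Rodriguez Hertz, \emph{Critical points for surface diffeomorphisms}, J. Mod. Dyn. 1 (2007).

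\bibitem[PS]{PS} E. Pujals and M. Sambarino, \emph{Homoclinic tangencies and hyperbolicity for surface diffeomorphisms}, Ann. of Math. 151 (2000).

\bibitem[Sh]{Sh} W. Shen, \emph{On the metric properties of multimodal interval maps and $C^2$ density of Axiom A}, Invent. Math. 156 (2004).

\bibitem[ST]{ST} W. Shen and M. Todd, \emph{Real $C^k$ Koebe principle}, Fund. Math. 185 (2005).

\bibitem[Sm1]{Sm1} D. Smania, \emph{Complex bounds for multimodal maps: bounded combinatorics}, Nonlinearity 14 (2001).

\bibitem[Sm2]{Sm2} D. Smania, \emph{Phase space universality for multimodal maps}, Bull. Braz. Math. Soc. 36 (2005).

\bibitem[Sm3]{Sm3} D. Smania, \emph{Solenoidal attractors with bounded combinatorics are shy}, Ann. of Math. 191 (2020).

\bibitem[Ya]{Ya} J. Yang, \emph{On regular H\'enon-like renormalization}, arXiv:2411.08317.

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

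\end{thebibliography}
\end{document}
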